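\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Roman{mthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prb}[thm]{Open Problem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\fld}{\Bbbk}
\newcommand{\F}{\mathbb{F}}
\newcommand{\AR}{\mathcal{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\De}{\varDelta}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\codim}{codim}

\title[Anisotropy, degenerations and monotonicity]{Anisotropy, degenerations, and the monotonicity of $h$- and $g$-vectors under subdivisions}
\author{Claude}
\date{Autonomous unpublished manuscript}

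\begin{document}

\begin{abstract}
We prove the conjecture of Kalai and Stanley that no subdivision of a Cohen--Macaulay complex decreases an entry of its $h$-vector. For spheres, and more generally for doubly Cohen--Macaulay complexes in characteristic two, we prove that no subdivision decreases an entry of the $g$-vector. Both inequalities extend to simplicial maps of odd degree between homology spheres. The proofs let a generic linear system degenerate along a simplicial map. For the $g$-vector, the differential formula behind anisotropy is used to bound the poles that arise.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{St92}, Stanley introduced local $h$-vectors to describe how the $h$-vector of a pure simplicial complex $\De$ changes when $\De$ is subdivided. Each face contributes its local $h$-polynomial times the $h$-polynomial of its link. He proved that local $h$-vectors of \emph{quasi-geometric} subdivisions are nonnegative. Hence such subdivisions do not decrease the $h$-vector of a Cohen--Macaulay complex \cite[Theorem~4.10]{St92}. Kalai and Stanley conjectured that this is true for all subdivisions; see \cite[Conjecture~4.11]{St92} and the accounts in \cite{Ath12,Ath16}.

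The local method cannot prove this. In an example of Chan recorded in \cite{St92}, the tetrahedron $1234$ is subdivided into $1234$ and $1235$, with the vertex $5$ inside the original triangle $123$. Its local $h$-polynomial is $-t^2$. The algebraic reason is that a linear system which places every new vertex in the span of its carrier is singular on $1235$, and so is not a system of parameters.

We take our tools from the proof of the generic Lefschetz theorem by Adiprasito, Papadakis and Petrotou \cite{APP}, which builds on \cite{AHL,PP}. Two ideas from that work are used here:
\begin{itemize}
\item[$\circ$] The linear system is a variable, and the degree map is a rational function of it.
\item[$\circ$] In characteristic two, derivatives of the self-pairing of a class are the squares of its pairings with other classes.
\end{itemize}
In \cite{APP} the second idea shows that a self-pairing is not zero, which is the anisotropy property. We use it as an inequality between orders of vanishing, in the role of a Cauchy--Schwarz inequality. This allows us to approach a singular linear system without losing control. The first result needs only the first idea, and it settles the conjecture.

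\begin{mthm}\label{mthm:h}
Let $\De$ be Cohen--Macaulay over a field $\fld$, and let $\De'$ be any subdivision of $\De$. Then
\[h_k(\De')\ \ge\ h_k(\De)\qquad\text{for all }k.\]
\end{mthm}

With anisotropy, the increase satisfies the inequalities of a Lefschetz theorem. Write $g_k=h_k-h_{k-1}$.

\begin{mthm}\label{mthm:g}
Let $\De$ be a $(d-1)$-dimensional complex that is doubly Cohen--Macaulay over $\F_2$, for instance a sphere. Let $\De'$ be any subdivision of $\De$. Then
\[h_m(\De')-h_j(\De')\ \ge\ h_m(\De)-h_j(\De)\qquad\text{whenever } 0\le j\le m\le d-j.\]
In particular, $g_k(\De')\ge g_k(\De)$ for $1\le k\le\frac{d+1}{2}$. If equality holds for one $k$ in this range, it holds for all larger $k$ in this range.
\end{mthm}

For spheres, the monotonicity of the $g$-vector follows from the $g$-theorem whenever the local $h$-vectors are nonnegative and unimodal. This covers regular subdivisions, by Stanley \cite{St92}, and vertex-induced ones, by Larson and Stapledon \cite{LS}, who also use anisotropy. Unimodality already fails for quasi-geometric subdivisions \cite{Ath12}. To our knowledge, these results and Stanley's theorem were the best available.

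When $\De$ is a sphere, the complex $\De'$ does not have to be a subdivision, or even homeomorphic to $\De$.

\begin{mthm}\label{mthm:map}
Let $\De$ be a homology $(d-1)$-sphere over $\fld$, and let $\De'$ be $(d-1)$-dimensional and Cohen--Macaulay over $\fld$. Suppose that a simplicial map $\De'\to\De$ is nonzero on $\widetilde H_{d-1}(\,\cdot\,;\fld)$. Then $h_k(\De')\ge h_k(\De)$ for all $k$. If $\fld=\F_2$ and $\De'$ is doubly Cohen--Macaulay, then all conclusions of Theorem~\ref{mthm:g} hold.
\end{mthm}

So if there is a simplicial map $\De'\to\De$ of odd degree between $\F_2$-homology spheres, then $g(\De')\ge g(\De)$. For edge contractions that satisfy the link condition, this follows from the $g$-theorem applied to the link of the edge, compare \cite{Nevo}. Moving two vertices together is also a familiar degeneration in that setting \cite{Whiteley,Murai}. The new step is to collapse all fibers of an arbitrary simplicial map at once and to bound the resulting poles by anisotropy.

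\section{Basic notions}\label{sec:basics}

All complexes are finite, and they are pure of dimension $d-1\ge0$ unless stated otherwise. We order the vertices, orient all faces accordingly, and write $[G:R]$ for incidence numbers. The face ring is $\fld[\De]$. For a polynomial $f$ and a face $G$, we obtain $f|_G$ by setting the variables outside $G$ to zero. Superscripts denote graded components.

\begin{dfn}[\cite{St92}]
A \textbf{subdivision} of $\De$ is a complex $\De'$ with a carrier map $\sigma:\De'\to\De$ with the following property. For every $G\in\De$, the set $\De'_G=\{G':\sigma(G')\subseteq G\}$ is a subcomplex that triangulates a ball of dimension $\dim G$, and $\sigma^{-1}(G)$ is its set of interior faces.
\end{dfn}

A Cohen--Macaulay complex is \textbf{doubly Cohen--Macaulay} if deleting any one vertex leaves a Cohen--Macaulay complex of the same dimension. We use the following standard facts, for which see \cite[Chapters II and III]{St96}.
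\begin{enumerate}
\item If $\De$ is Cohen--Macaulay, then every link has reduced homology only in its top dimension. Moreover, the face ring is free over the ring generated by any linear system of parameters, with $h_k(\De)$ generators in degree $k$.
\item If $\De$ is doubly Cohen--Macaulay, then the socle of every Artinian reduction lies in degree $d$. Homology spheres are doubly Cohen--Macaulay.
\item Both properties depend only on the underlying space (Munkres, Walker), so they pass to subdivisions.
\end{enumerate}

\textbf{Polynomial cycles.} A \textbf{polynomial chain} is a sum $\sum_G z_G\cdot G$ over faces of one dimension, where $z_G$ is a polynomial in the variables of $G$. We set
\[\partial(z_G\cdot G)=\sum_R[G:R]\;z_G|_R\cdot R.\]
Let $\Omega(\De)$ be the space of polynomial $(d-1)$-chains with zero boundary. It is graded by the degree of the entries, and it is a $\fld[\De]$-module by $(fz)_F=f|_F\,z_F$. The part belonging to a monomial with support $G$ is the top reduced homology of $\lk_G\De$. In particular, $\Omega^0(\De)$ is the space of ordinary $(d-1)$-cycles. This is Gr\"abe's description of the canonical module \cite{Graebe}.

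\textbf{The degree map.} Extend scalars to a field $E\supseteq\fld$. Let $\V$ be a matrix with a column $a_v\in E^d$ for each vertex, such that any $d$ columns are independent. Its rows define a linear system of parameters $\Theta=(\theta_1,\dots,\theta_d)$, and we put $\AR(\De)=E[\De]/(\Theta)$.

Let $y=(y_1,\dots,y_d)$ be new variables. For a facet $F$, let $|\V_F|$ be the corresponding minor, and let $\xi^F$ be the unique vector supported on $F$ with $\sum_v\xi^F_va_v=y$. For $z\in\Omega(\De)$ and $f\in E[\De]$, define
\begin{equation}\label{eq:deg}
\deg_z(f)\ =\ \sum_{F}\frac{z_F(\xi^F)\,f(\xi^F)}{|\V_F|\,\prod_{v\in F}\xi^F_v}.
\end{equation}
For an ordinary cycle $z$, this is the usual localization formula for the degree map \cite{Brion,KX}. Clearly $\deg_{f'z}(f)=\deg_z(f'f)$ and $\deg_z(\theta_rf)=y_r\deg_z(f)$.

\begin{lem}\label{lem:duality}
The function $\deg_z(f)$ is a polynomial in $y$. If $z\in\Omega^i(\De)$ and $f\in E[\De]^k$, it is homogeneous of degree $i+k-d$. Hence it induces a pairing
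\[\AR^k(\De)\ \times\ \big(\Omega(\De)/\Theta\,\Omega(\De)\big)^{d-k}\ \longrightarrow\ E.\]
If $\De$ is Cohen--Macaulay, this pairing is perfect.
\end{lem}

\begin{proof}
For a ridge $R$, put $\lambda_R(y)=\det(y,(a_w)_{w\in R})$. If $F=R\cup\{v\}$, then Cramer's rule gives $|\V_F|\,\xi^F_v=[F:R]\,\lambda_R$. Distinct ridges give nonproportional forms, so \eqref{eq:deg} has at most simple poles, along the hyperplanes $\lambda_R=0$. On such a hyperplane, the vectors $\xi^F$ with $F\supset R$ all equal one vector $\xi$, supported on $R$. There $\lambda_R\deg_z(f)$ restricts to
\[\frac{f(\xi)}{\prod_{w\in R}\xi_w}\ \sum_{F\supset R}[F:R]\;z_F|_R(\xi)\ =\ 0.\]
So there are no poles. Homogeneity is clear, and a polynomial of negative degree is zero. This gives the pairing.

Identify $S=E[\Theta]$ with $E[y]$. The map
\[\Omega(\De)\longrightarrow\Hom_S(E[\De],S)(-d),\qquad z\longmapsto\deg_z,\]
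is $S$-linear and preserves degrees. It is injective, since $\deg_z(\prod_{v\in F}x_v)=z_F(\xi^F)/|\V_F|$.

Let $\De$ be Cohen--Macaulay. By fact (1), the target has Hilbert series $t^dh(1/t)/(1-t)^d$, where $h$ is the $h$-polynomial. The same fact shows that the source has Hilbert series
\[\sum_{G\in\De}(-1)^{d-1-|G|}\,\widetilde\chi(\lk_G\De)\Big(\frac{t}{1-t}\Big)^{|G|}
=\sum_{G\in\De}\frac{(-1)^{d-|G|}}{(1-t)^{|G|}}
=\frac{t^dh(1/t)}{(1-t)^d}.\]
Thus the map is an isomorphism of free $S$-modules. Reducing modulo $\Theta$ proves the last claim.
\end{proof}

\begin{cor}\label{cor:gen}
If $\De$ is doubly Cohen--Macaulay over $\fld$, then $\Omega(\De)$ is generated over $E[\De]$ by ordinary cycles with coefficients in $\fld$.
\end{cor}

\begin{proof}
Let $k<d$. A class in $\AR^k(\De)$ that pairs to zero with $\sum_vx_v\Omega^{d-k-1}(\De)$ lies in the socle, by Lemma~\ref{lem:duality}. It vanishes by fact (2). Hence $\Omega^{d-k}(\De)=\sum_vx_v\Omega^{d-k-1}(\De)$. In degrees above $d$ we have $\Omega(\De)=\Theta\,\Omega(\De)$.
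\end{proof}

\section{Application: lower bounds from labelings}

Before the proofs, we show how Theorem~\ref{mthm:map} is used. Any labeling of the vertices that defines a map of odd degree onto a sphere gives a lower bound.

Let $\De'$ be doubly Cohen--Macaulay over $\F_2$. Choose a nonzero $(d-1)$-cycle and a facet $F=\{v_1,\dots,v_d\}$ in its support. Label $v_i$ by $i$, and all other vertices by $d+1$. This defines a map to the boundary of a $d$-simplex, and $F$ is the only facet over $\{1,\dots,d\}$. We recover the inequalities $h_j(\De')\le h_m(\De')$ of \cite{APP}. Larger targets give more.

\begin{cor}
Let $\De'$ be a $(d-1)$-dimensional flag complex that is doubly Cohen--Macaulay over $\F_2$. Then
\[h_m(\De')-h_j(\De')\ \ge\ \binom dm-\binom dj\qquad\text{whenever } 0\le j\le m\le d-j.\]
\end{cor}

\begin{proof}
Choose $F$ as above and label $v_i$ by $+i$. Since $\De'$ is flag, every other vertex fails to be adjacent to some $v_i$. Label it by $-i$ for one such $i$. No edge has opposite labels, so we obtain a simplicial map to the boundary of the $d$-dimensional cross-polytope, which has $h_k=\binom dk$. Only $F$ lies over the positive facet, so the image of our cycle is nonzero. Apply Theorem~\ref{mthm:map}.
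\end{proof}

The case $j=0$ is a theorem of Athanasiadis \cite{Ath11}.

\begin{rem}
Neither kind of hypothesis in the theorems can simply be dropped. Subdividing an edge of a simplex changes the $h$-polynomial from $1$ to $1+t$, so $g_2$ can decrease for Cohen--Macaulay complexes. Identifying two vertices at distance at least three in a sphere of dimension $d-1\ge2$ gives a map that is bijective on facets. Yet the target has larger $h_2$ and larger $g_2$ than the source.
\end{rem}

\section{Transfers and the degenerating linear system}

\subsection{Transfers}

Let $\ph:\De'\to\De$ be a simplicial map. We write $X_i$ for the variables of $\De$ and $x_v$ for those of $\De'$. The substitution
\[\ph^*X_i\ =\ \sum_{\ph(v)=i}x_v\]
sends nonfaces to sums of nonfaces, so it defines a ring map $\ph^*:\fld[\De]\to\fld[\De']$.

We also push polynomial $(d-1)$-chains forward. If $\ph$ is not injective on a facet $F'$, then $\ph_*$ discards the term of $F'$. Otherwise it moves this term to $\ph(F')$, renames $x_v$ as $X_{\ph(v)}$, and multiplies by the orientation sign.

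\begin{dfn}
A \textbf{transfer} for $\ph$ is a degree-preserving $\fld$-linear map $\tau:\Omega(\De)\to\Omega(\De')$ such that, for all $z\in\Omega(\De)$ and $f\in\fld[\De]$,
\begin{enumerate}
\item[(a)] $\tau(fz)=\ph^*f\cdot\tau z$;
\item[(b)] every entry of $\tau z$ is the restriction of a polynomial in the $\ph^*X_i$;
\item[(c)] $\ph_*\tau z=z$.
\end{enumerate}
\end{dfn}

\begin{lem}\label{lem:transfer}
In the situation of each of the three main theorems, there is a simplicial map $\De'\to\De$ with a transfer.
\end{lem}

\begin{proof}
Consider first Theorem~\ref{mthm:map}, with the given map $\ph$. Every link in $\De$ has one-dimensional top homology, spanned by the restriction of the fundamental cycle $\mu$. So $\Omega(\De)$ is the free $\fld[\De]$-module generated by $\mu$. Choose a cycle $\mu'$ with $\ph_*\mu'=\mu$, and put $\tau(f\mu)=\ph^*f\cdot\mu'$.

Now let $\De'$ be a subdivision. As in Sperner's lemma, send each vertex $v$ to any vertex $\ph(v)$ of its carrier. Then $\ph$ maps $\De'_G$ into the simplex $G$, so it is simplicial.

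The complexes $\De'_G$ with $G\neq\emptyset$ are acyclic. By induction on dimension, we can therefore choose an augmentation-preserving chain map $s$ from $\De$ to $\De'$ such that $s(G)$ is supported on $\De'_G$. The chain $\ph_*s(G)$ is a multiple of $G$, and inductively it has boundary $\partial G$. Hence $\ph_*s(G)=G$. Define
\[\tau z\ =\ \sum_F\ph^*z_F\cdot s(F),\]
where polynomials are restricted to the faces they multiply.

On faces of $\De'_G$, the forms $\ph^*X_i$ with $i\notin G$ vanish. This gives (a), and also
\[\partial\tau z\ =\ \sum_R\ph^*\Big(\sum_{F\supset R}[F:R]\,z_F|_R\Big)\cdot s(R)\ =\ 0.\]
Property (b) is clear, and (c) follows from $\ph_*s(F)=F$.
\end{proof}

\begin{rem}
Only the acyclicity of the $\De'_G$ was used. So Theorems~\ref{mthm:h} and~\ref{mthm:g} hold for any order-preserving carrier map with $\sigma^{-1}(\emptyset)=\{\emptyset\}$ whose complexes $\De'_G$, $G\ne\emptyset$, are acyclic over the field in question. In this generality one assumes that both complexes are (doubly) Cohen--Macaulay of the same dimension.
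\end{rem}

\subsection{The degeneration}\label{sec:setup}

From now on, $\De$ and $\De'$ are Cohen--Macaulay over $\fld$, and $\ph:\De'\to\De$ has a transfer $\tau$.

\textbf{Setup.} Take independent variables $a_{r,i}$ and $b_{r,v}$, for $1\le r\le2d$, vertices $i$ of $\De$ and vertices $v$ of $\De'$. Take one more variable $\eps$. Put
\[K=\fld(a,b),\qquad L=K(\eps),\qquad \OO=K[\eps]_{(\eps)}.\]
Let $\nu$ be the order of vanishing at $\eps=0$, on $L$ and on $L(y)$, with $\nu(0)=\infty$. A bar denotes reduction modulo $\eps$. Define
\[\rho_r=\sum_ia_{r,i}X_i,\qquad\quad \rho'_r=\ph^*\rho_r+\sum_vb_{r,v}\,\eps x_v.\]
The first $d$ forms are our linear systems: $\theta_r=\rho_r$ and $\theta'_r=\rho'_r$. The others are written $\ell_r=\rho_{d+r}$ and $\ell'_r=\rho'_{d+r}$. They are needed only in Sections~\ref{sec:identities} and~\ref{sec:proof}.

We form $\AR(\De)$ over $K$ and $\AR(\De')$ over $L$, and extend $\tau$ linearly. The matrix $\V'$ of $\Theta'$ has columns
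\[a'_v\ =\ a_{\ph(v)}+\eps\,b_v.\]
Its entries are algebraically independent over $\fld$. At $\eps=0$, however, it is singular on every facet that $\ph$ collapses.

\begin{lem}\label{lem:limit}
Let $z\in\Omega^{d-k}(\De)$ have coefficients in $K$, and let $p\in\OO[X]^k$. Then
\[\deg_{\tau z}(\ph^*p)\in\OO\qquad\text{and}\qquad\overline{\deg_{\tau z}(\ph^*p)}\ =\ \deg_z(\bar p).\]
\end{lem}

\begin{proof}
We examine the terms of \eqref{eq:deg}. If $\ph$ is injective on $F'$, then $|\V'_{F'}|$ and the $\xi^{F'}_v$ with $v\in F'$ have order zero. They reduce to $\pm|\V_{\ph(F')}|$ and $\xi^{\ph(F')}_{\ph(v)}$. By (c), these terms together reduce to $\deg_z(\bar p)$. It remains to show that each other term has positive order.

Let $F'$ be collapsed, with $n=|\ph(F')|<d$, and write $\xi=\xi^{F'}$. For $i\in\ph(F')$, choose a representative $v_i\in F'$ over $i$. For every other $v\in F'$ over $i$, put $c_v=b_v-b_{v_i}$, so that $a'_v-a'_{v_i}=\eps c_v$. The $d$ vectors $a'_{v_i}$ and $c_v$ have determinant of order zero, because their reductions have algebraically independent entries. This has two consequences.

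First, we have
\[y\ =\ \sum_i(\ph^*X_i)(\xi)\;a'_{v_i}\ +\ \sum_v\eps\xi_v\,c_v.\]
So every $(\ph^*X_i)(\xi)$ has nonnegative order. By (b), the numerator of the term of $F'$ has nonnegative order.

Second, $\nu(|\V'_{F'}|)=d-n$. The same column operations show that the determinant of $y$ and the $a'_w$, for $w\in F'\setminus v$, has order exactly $d-1-|\ph(F'\setminus v)|$. By Cramer's rule, $\nu(\xi_v)=0$ if $v$ is alone in its fiber in $F'$, and $\nu(\xi_v)=-1$ otherwise.

Let $\kappa\ge1$ be the number of fibers in $F'$ with at least two elements. They contain $d-n+\kappa$ vertices in total. Therefore
\[\nu\Big(|\V'_{F'}|\prod_{v\in F'}\xi_v\Big)\ =\ (d-n)-(d-n+\kappa)\ =\ -\kappa,\]
and the term has order at least $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:h} and of the first part of Theorem~\ref{mthm:map}]
Let $\tau$ be given by Lemma~\ref{lem:transfer}, and put $N=h_k(\De)$. By Lemma~\ref{lem:duality}, there are $p_1,\dots,p_N\in K[X]^k$ and $z_1,\dots,z_N\in\Omega^{d-k}(\De)$ such that the matrix $(\deg_{z_i}(p_j))$ is invertible. By Lemma~\ref{lem:limit}, the matrix $(\deg_{\tau z_i}(\ph^*p_j))$ has entries in $\OO$ and reduces to this one. So it is invertible too. Hence the $\ph^*p_j$ are linearly independent in $\AR^k(\De')$, which has dimension $h_k(\De')$.
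\end{proof}

This argument says nothing about $g_k$. A relation $\ph^*p=\ell'_1u$ involves an unknown class $u$, which need not be a pullback and could have poles at $\eps=0$. We now develop the tool that controls it.

\section{Identities and estimates for the degree}\label{sec:identities}

For the rest of the proofs, $\fld=\F_2$.

\subsection{Derivatives of a self-pairing}

The next formula is the source of anisotropy. Cases of it appear in \cite{PP,APP}. In this form it was conjectured in \cite{PP} and proved by Karu and Xiao \cite{KX}; see \cite{AKOPP} for its relation to the Frobenius map. We include a short proof. For a monomial $M$, let $\sqrt M$ be its square root if it is a square, and $0$ otherwise.

\begin{lem}\label{lem:formula}
Regard the entries of $\V$ as variables over $\F_2$, and let $\partial_{r,v}$ differentiate the entry in row $r$ and column $v$. Let $\mu$ be an ordinary cycle over $\F_2$, let $M$ be a monomial of degree $d$, and let $v_1,\dots,v_d$ be vertices, not necessarily distinct. Then
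\[\partial_{1,v_1}\cdots\partial_{d,v_d}\,\deg_\mu(M)\ =\ \deg_\mu\Big(\sqrt{M\,x_{v_1}\cdots x_{v_d}}\Big)^2.\]
\end{lem}

\begin{proof}
Squaring is additive, so we may treat each term of \eqref{eq:deg} separately. Write $x^\alpha=Mx_{v_1}\cdots x_{v_d}$ and $x_F=\prod_{v\in F}x_v$. If $x^\alpha$ is not supported on $F$, then $F$ contributes zero to both sides. Assume that it is.

For a rational function $P$ over $\F_2$ in the variables of $F$, put $T(P)=P(\xi)/|\V_F|$, where $\xi=\V_F^{-1}y$. For $v\in F$ we have
\[\partial_{r,v}\,\xi=\xi_v\,\frac{\partial\xi}{\partial y_r},\qquad\quad\partial_{r,v}|\V_F|=|\V_F|\,\frac{\partial\xi_v}{\partial y_r}.\]
Hence $\partial_{r,v}T(P)=\frac{\partial}{\partial y_r}T(x_vP)$. Iterating, we find
\[\partial_{1,v_1}\cdots\partial_{d,v_d}\,T(M/x_F)\ =\ \frac{\partial^d}{\partial y_1\cdots\partial y_d}\,T(x^\alpha/x_F).\]
In characteristic two, the operators $\partial/\partial x_v$ commute and have square zero. So the linear change of variables from $y$ to $\xi$ turns $\prod_r\partial/\partial y_r$ into $|\V_F|^{-1}\prod_{v\in F}\partial/\partial x_v$.

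The product $\prod_{v\in F}\partial/\partial x_v$ sends $x^\alpha/x_F$ to $x^\alpha/x_F^2$ if all $\alpha_v$ are even, and to $0$ otherwise. The result is therefore $T(\sqrt{x^\alpha}/x_F)^2$, as claimed.
\end{proof}

We need this for arbitrary classes, and with additional linear forms.

\begin{cor}\label{cor:formula}
Let $E$ have characteristic two, and let $e=d-2j\ge0$. Let $\rho_1,\dots,\rho_{d+e}$ be linear forms over $E$, the first $d$ of which form a system $\Theta$ as in Section~\ref{sec:basics}. Let $D_1,\dots,D_{d+e}$ be derivations of $E$, acting on coefficients. Put $\lambda_r=D_r\rho_r$, and assume that $D_s\rho_r=0$ for $s\neq r$ and $D_s\lambda_r=0$ for all $r,s$.

Then for every ordinary cycle $\mu$ over $\F_2$ and every $u\in E[x]^j$,
\[D_1\cdots D_{d+e}\,\deg_\mu(u^2\rho_{d+1}\cdots\rho_{d+e})\ =\ \sum_\alpha c_\alpha\deg_\mu(u\,x^\alpha)^2,\]
where $c_\alpha$ is the coefficient of $x^{2\alpha}$ in $\lambda_1\cdots\lambda_{d+e}$. In particular, if $\lambda_1\cdots\lambda_{d+e}=w^2$, then the right side is $\deg_\mu(uw)^2$.
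\end{cor}

\begin{proof}
Write $u^2=\sum_\beta u_\beta^2x^{2\beta}$. Every derivation kills the $u_\beta^2$. The last $e$ derivations replace $\rho_{d+1},\dots,\rho_{d+e}$ by $\lambda_{d+1},\dots,\lambda_{d+e}$. By the chain rule, for $r\le d$ the derivation $D_r$ acts on the degree of a monomial as $\sum_v\lambda_{r,v}\partial_{r,v}$, where $\lambda_r=\sum_v\lambda_{r,v}x_v$. Now expand, apply Lemma~\ref{lem:formula}, and use the additivity of squaring.
\end{proof}

In the setup of Section~\ref{sec:setup}, the derivations $\partial/\partial a_{r,i}$ and $\partial/\partial b_{r,v}$ affect only the forms with index $r$, and
\begin{equation}\label{eq:der}
\frac{\partial\rho_r}{\partial a_{r,i}}=X_i,\qquad\frac{\partial\rho'_r}{\partial a_{r,i}}=\ph^*X_i,\qquad\frac{\partial\rho'_r}{\partial b_{r,v}}=\eps x_v.
\end{equation}
So Corollary~\ref{cor:formula} applies to any choice of one such derivation for each $r$. Its first consequence is the characteristic two Lefschetz property of \cite{APP}, in the form we need.

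\begin{cor}\label{cor:inj}
Let $0\le t\le d-2j$. If $\De'$ is doubly Cohen--Macaulay, then multiplication by $\ell'_1\cdots\ell'_t$ is injective on $\AR^j(\De')$. If $\De$ is doubly Cohen--Macaulay, then multiplication by $\ell_1\cdots\ell_t$ is injective on $\AR^j(\De)$.
\end{cor}

\begin{proof}
Suppose that $\ell'_1\cdots\ell'_tu=0$. Then $\deg_\mu(u^2\ell'_1\cdots\ell'_{d-2j})=0$ for every ordinary cycle $\mu$ over $\F_2$. Corollary~\ref{cor:formula}, with the derivations $\partial/\partial b_{r,v}$, gives $\deg_\mu(uw)=0$ for every monomial $w$ of degree $d-j$. By Corollary~\ref{cor:gen} and Lemma~\ref{lem:duality}, $u=0$. For $\De$, use the derivations $\partial/\partial a_{r,i}$.
\end{proof}

\subsection{An inequality of Cauchy--Schwarz type}

Let $\mathcal M\subset L[x]$ be the $\OO$-algebra generated by the forms $\ph^*X_i$ and $\eps x_v$. Let $\mathcal Y$ be the ideal of $\mathcal M$ generated by the $\eps x_v$. By definition,
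\begin{equation}\label{eq:cong}
\rho'_r\in\mathcal M\qquad\text{and}\qquad\rho'_r\equiv\ph^*\rho_r\pmod{\mathcal Y}.
\end{equation}

\begin{prp}\label{prp:cs}
Let $\mu$ be an ordinary cycle of $\De'$ over $\F_2$, let $e=d-2j\ge0$, and let $u\in L[x]^j$. Put $q=\deg_\mu(u^2\ell'_1\cdots\ell'_e)$. Then
\begin{align*}
2\,\nu\big(\deg_\mu(uw)\big)&\ \ge\ \nu(q)&&\text{for all }w\in\mathcal M^{d-j},\\
2\,\nu\big(\deg_\mu(uw)\big)&\ \ge\ \nu(q)+1&&\text{for all }w\in\mathcal Y^{d-j}.
\end{align*}
\end{prp}

\begin{proof}
The derivations in \eqref{eq:der} preserve $\OO$ and kill $\eps$, so they never decrease $\nu$. We may assume that $w$ is a product of $d-j$ generators of $\mathcal M$, and in the second case that one of them is some $\eps x_v$. Note that $d+e=2(d-j)$.

For the first inequality, choose the derivations so that the list $\lambda_1,\dots,\lambda_{d+e}$ contains each factor of $w$ twice. Corollary~\ref{cor:formula} exhibits $\deg_\mu(uw)^2$ as an iterated derivative of $q$, so its order is at least $\nu(q)$.

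For the second, write $w=w_0\cdot\eps x_v$. Use each factor of $w_0$ twice, and take $\eps x_v$ and $\ph^*X_{\ph(v)}$ as the last two forms. The product is
\[\eps\,w_0^2x_v^2\ +\ \eps\sum_{v'\ne v,\ \ph(v')=\ph(v)}w_0^2\,x_vx_{v'}.\]
All monomials of $w_0^2$ are squares, so no monomial in the sum is a square. The corresponding derivative of $q$ is therefore
\[\eps\deg_\mu(uw_0x_v)^2\ =\ \eps^{-1}\deg_\mu(uw)^2.\]
Its order is again at least $\nu(q)$.
\end{proof}

\section{Proving the monotonicity of the $g$-vector}\label{sec:proof}

We keep the setup of Section~\ref{sec:setup}, with $\fld=\F_2$, and assume that $\De$ and $\De'$ are doubly Cohen--Macaulay. By Lemma~\ref{lem:transfer}, this covers Theorem~\ref{mthm:g} and the second part of Theorem~\ref{mthm:map}.

\subsection{Divisibility passes to the limit}

Fix $0\le j<m\le d-j$. Put $t=m-j$ and $e=d-2j$, so that $t\le e$. Abbreviate $\pi=\ell_1\cdots\ell_t$ and $\pi'=\ell'_1\cdots\ell'_t$.

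\begin{prp}\label{prp:div}
Let $p\in\OO[X]^m$. If $\ph^*p\in\pi'\AR^j(\De')$, then $\bar p\in\pi\AR^j(\De)$.
\end{prp}

\begin{proof}
Write $\ph^*p=\pi'u$ in $\AR^m(\De')$, with $u\in L[x]^j$.

\textbf{Step 1. The pairings of $u$ have no poles.} Let $\mu'$ be an ordinary cycle of $\De'$ over $\F_2$. Then
\[q\ :=\ \deg_{\mu'}(u^2\ell'_1\cdots\ell'_e)\ =\ \deg_{\mu'}\big(u\cdot\ph^*p\cdot\ell'_{t+1}\cdots\ell'_e\big).\]
The element $\ph^*p\cdot\ell'_{t+1}\cdots\ell'_e$ lies in $\mathcal M^{d-j}$. So Proposition~\ref{prp:cs} gives $2\nu(q)\ge\nu(q)$, that is, $\nu(q)\ge0$. Applying the proposition once more, we obtain
\begin{equation}\label{eq:bound}
\deg_{\mu'}(u\,\mathcal M^{d-j})\subseteq\OO\qquad\text{and}\qquad\deg_{\mu'}(u\,\mathcal Y^{d-j})\subseteq\eps\OO.
\end{equation}

\textbf{Step 2. The limit of $u$ is a class on $\De$.} By Corollary~\ref{cor:gen}, over $K$ the module $\Omega(\De)$ is spanned by elements $f\mu$. Here $f\in K[X]$ is homogeneous and $\mu$ is an ordinary cycle over $\F_2$. We have $\tau(f\mu)=\ph^*f\cdot\tau\mu$, and $\tau\mu$ is an ordinary cycle of $\De'$ over $\F_2$. By \eqref{eq:bound}, we can therefore define a $K$-linear functional
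\[U:\Omega^{d-j}(\De)\longrightarrow K,\qquad U(z)=\overline{\deg_{\tau z}(u)}.\]
If $f$ has degree $d-j-1$, then \eqref{eq:cong} and \eqref{eq:bound} give
\[U(\theta_rf\mu)\ =\ \overline{\deg_{\tau\mu}(u\cdot\ph^*f\cdot\ph^*\theta_r)}\ =\ \overline{\deg_{\tau\mu}(u\cdot\ph^*f\cdot\theta'_r)}\ =\ 0.\]
So $U$ vanishes on $\Theta\,\Omega(\De)$. By Lemma~\ref{lem:duality}, there is a class $u_0\in\AR^j(\De)$ with $U(z)=\deg_z(u_0)$ for all $z$.

\textbf{Step 3. The relation survives.} Let $z=f\mu$, with $f$ of degree $d-m$. By \eqref{eq:cong} we have $\ph^*\pi\equiv\pi'$ modulo $\mathcal Y$. Using \eqref{eq:bound} and then Lemma~\ref{lem:limit}, we get
\[\deg_z(\pi u_0)\ =\ U(\pi z)\ =\ \overline{\deg_{\tau\mu}(u\cdot\ph^*f\cdot\pi')}\ =\ \overline{\deg_{\tau z}(\ph^*p)}\ =\ \deg_z(\bar p).\]
These $z$ span $\Omega^{d-m}(\De)$. Hence $\bar p=\pi u_0$ by Lemma~\ref{lem:duality}.
\end{proof}

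\subsection{The inequalities}

Let $N^m$ and $J^m$ be the kernels of the maps
\[L[X]^m\xrightarrow{\ \ph^*\ }\AR^m(\De')/\pi'\AR^j(\De')\qquad\text{and}\qquad K[X]^m\longrightarrow\AR^m(\De)/\pi\AR^j(\De).\]
The module $N^m\cap\OO[X]^m$ is a direct summand of $\OO[X]^m$. So its reduction $\bar N^m\subseteq K[X]^m$ has the same codimension as $N^m$. Proposition~\ref{prp:div} says that $\bar N^m\subseteq J^m$. With Corollary~\ref{cor:inj}, we conclude that
\begin{equation}\label{eq:chain}
h_m(\De')-h_j(\De')\ \ge\ \codim N^m\ =\ \codim\bar N^m\ \ge\ \codim J^m\ =\ h_m(\De)-h_j(\De).
\end{equation}
The case $j=m$ is trivial, so this proves the inequalities.

\subsection{Persistence of equality}

Now take $t=1$. Then $N^k$ and $J^k$ are the graded components of two ideals. The first is the kernel of $L[X]\to B:=\AR(\De')/(\ell'_1)$. The second is generated by $\Theta$, $\ell_1$ and the nonface ideal $I_\De$. Let $C\subseteq B$ be the image of $L[X]$.

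Suppose that $g_k(\De')=g_k(\De)$, where $k\ge1$ and $k+1\le\frac{d+1}2$. Then both inequalities in \eqref{eq:chain} are equalities for $m=k$. So $C^k=B^k$ and $\bar N^k=J^k$.

The first equality gives
\[B^{k+1}\ =\ B^1C^{k-1}C^1\ \subseteq\ B^kC^1\ =\ C^{k+1}.\]
Since $\ph^*$ kills $I_\De$ and $k\ge1$, the second gives
\[\bar N^{k+1}\ \supseteq\ K[X]^1J^k+I_\De^{k+1}\ =\ J^{k+1}.\]
Hence both inequalities in \eqref{eq:chain} are equalities for $m=k+1$, that is, $g_{k+1}(\De')=g_{k+1}(\De)$. Induction on $k$ completes the proofs of Theorems~\ref{mthm:g} and~\ref{mthm:map}. \qed

\section{Open problems}

A simplicial map of nonzero degree between spheres bounds the $h$-vector of the target, by Theorem~\ref{mthm:map} over $\mathbb Q$. Our argument for the $g$-vector needs the degree to be odd.

\begin{prb}
Let $\De'\to\De$ be a simplicial map of nonzero even degree between spheres of the same dimension. Is $g(\De')\ge g(\De)$?
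\end{prb}

Step 2 of Proposition~\ref{prp:div} uses the Cohen--Macaulay property of the target to recognize a functional as a class. For manifolds, lower homology obstructs this step.

\begin{prb}
Does Theorem~\ref{mthm:g} hold for subdivisions of closed manifolds?
\end{prb}

Finally, when $\De$ is the boundary of a simplex, the generalized lower bound theorem describes the spheres with $g_k(\De')=g_k(\De)$ as the $(k-1)$-stacked ones.

\begin{prb}
For a general sphere $\De$, describe the maps of odd degree $\De'\to\De$ with $g_k(\De')=g_k(\De)$.
\end{prb}

\end{document}
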